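\documentclass[a4paper, reqno, 10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsthm, amsfonts, amssymb, amsmath}
\usepackage{hyperref}

\newtheorem{theoremalphabetical}{Theorem}
\renewcommand{\thetheoremalphabetical}{\Alph{theoremalphabetical}}
\newtheorem{corollaryalphabetical}[theoremalphabetical]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{appproposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
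\newcommand{\CH}{\mathcal{H}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\Gb}{\overline{\Gamma}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\title[Cohomology of Drinfeld Modular Groups]{The Cohomology of Drinfeld Modular Groups in the Defining Characteristic}
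\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a congruence subgroup of $\GL_{d+1}$ over a global function field of characteristic $p$, acting on the Drinfeld upper half space of dimension $d$. We prove that, in degrees less than $d$, the cohomology of $\Gamma$ with $p$-torsion coefficients is the continuous cohomology of its congruence completion. The range is optimal, and there is no restriction on the curve, the constant field or the level. This is an analogue in the defining characteristic of the vanishing theorems of Garland and Harder, and it extends the $p$-part of the congruence subgroup property to all degrees below the rank.

We deduce it from a structure theorem: the mod $p$ modular symbols of all ranks form an algebra under parabolic induction, and the relations of its associated graded algebra are generated in rank two.
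\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $F$ be a global function field of characteristic $p$ with a distinguished place $\infty$. Let $K=F_\infty$, and let $A\subset F$ be the ring of functions regular away from $\infty$. Put $n=d+1$. The Drinfeld modular groups, i.e.\ the congruence subgroups $\Gamma\subset\GL_n(F)$ commensurable with $\GL_n(A)$, act discontinuously on the Drinfeld upper half space $\CX\subset\BP^d_K$. The quotients are the components of the moduli spaces of Drinfeld modules of rank $n$. To pass from the cohomology of $\CX$ to that of a quotient one needs the group cohomology of $\Gamma$. With coefficients in a field of characteristic zero, the latter vanishes in all degrees strictly between $0$ and $d$. This is a theorem of Harder \cite{Harder}, preceded by Garland's theorem for cocompact lattices \cite{Garland}. Vanishing of this kind underlies the work of Schneider and Stuhler \cite{SS} on quotients of $\CX$, and Schneider's study of local systems on them \cite{Schneider}, in which the holomorphic discrete series were introduced.

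The representations produced by $\CX$ itself, however, have coefficients in $K$. Linden \cite{Linden}, extending work of Orlik \cite{Orlik}, has described the sections $H^0(\CX,\CE)$ of a homogeneous vector bundle by a filtration which begins with the algebraic representation $H^0(\BP^d_K,\CE)$. For coefficients of characteristic $p$ the positivity behind Garland's method is unavailable, and its conclusion is false: a principal congruence subgroup has non-trivial finite $p$-groups as quotients. More generally, the closure $\Gb$ of $\Gamma$ in the finite adelic group supplies cohomology classes of purely local origin. We show that below degree $d$ there are no others.

\begin{theoremalphabetical}[Theorem \ref{thm:main}]\label{thm:A}
Let $\Gamma\subset\GL_{d+1}(F)$ be a congruence subgroup and $M$ a discrete $\Gb$-module of finite $p$-power order. Then the restriction map
\[
H^i_\cts(\Gb,M)\lra H^i(\Gamma,M)
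\]
is bijective for $i<d$ and injective for $i=d$. In particular, for $0<i<d$, every class in $H^i(\Gamma,\Fp)$ vanishes on a congruence subgroup of $\Gamma$.
\end{theoremalphabetical}

For $i=1$ this follows from the congruence subgroup theorem of Bass, Milnor and Serre \cite{BMS}. By a theorem of Wortman \cite{Wortman}, surjectivity fails for $i=d$. Theorem \ref{thm:A} also applies to algebraic coefficients, where it separates the dependence on the group from the dependence on the representation.

\begin{corollaryalphabetical}[Corollary \ref{cor:local}]\label{cor:B}
Let $V$ be a finite-dimensional algebraic representation of $\SL_{d+1}$ over $F$. There are integers $h^0(V),\ldots,h^{d-1}(V)$ such that, for all congruence subgroups $\Gamma\subset\SL_{d+1}(F)$ and all $i<d$,
\[
\dim_F H^i(\Gamma,V)=\sum_{a+b=i}h^b(V)\cdot\dim_{\Fp}H^a_\cts(\Gb,\Fp).
\]
For almost every prime $v$ of $A$, one has $h^b(V)=\dim_{F_v}H^b_\cts\big(\SL_{d+1}(\CO_v),V\otimes_FF_v\big)$.
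\end{corollaryalphabetical}

Both statements come from a result about the top degree. Let $\BA$ be the ring of adeles away from $\infty$, and $\St_n$ the Steinberg module of $\GL_n(F)$ over $\Fp$. The \emph{modular symbols} of rank $n$ form the smooth $\GL_n(\BA)$-representation
\[
\CS_n=\varinjlim_U\Hom_{\GL_n(F)}\big(\St_n,\Fun(\GL_n(\BA)/U)\big),
\]
where $U$ runs through the compact open subgroups. For $n=2$ and small $U$, the term of level $U$ is dual to an $\Fp$-form of the Drinfeld cusp forms of weight two \cite{Teitelbaum}. Writing $\times$ for parabolic induction, there are associative products $\CS_a\times\CS_b\to\CS_{a+b}$. In analogy with \cite{Kapranov} we call $\CS=(\CS_n)_{n\geq1}$ the \emph{Hall algebra}, and we filter it by the number of factors. Let $\CT_n$ be the quotient of $\CS_n$ by all products. Let $\CC_2\subset\CT_1\times\CT_1$ be the subrepresentation of functions which factor over the determinant.

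\begin{theoremalphabetical}[Theorem \ref{thm:free}]\label{thm:C}
The graded algebra $\gr\CS$ is the quotient of the free associative algebra on $(\CT_n)_{n\geq1}$, with respect to $\times$, by the ideal generated by $\CC_2$. For $n\geq2$, the representation $\CT_n$ has no non-zero $\SL_n(\BA)$-invariant vector.
\end{theoremalphabetical}

The closest published results in arbitrary degree concern number fields. Calegari and Emerton \cite{CE} proved that the completed homology of $\SL_n(\BZ)$ in a fixed degree stabilizes for large $n$. Calegari \cite{Calegari} expressed the stable value through algebraic $K$-theory, and Randal-Williams \cite{RW} computed the resulting cohomology of congruence subgroups in a range. The argument of \cite{CE} uses that Iwasawa algebras of compact $p$-adic Lie groups are noetherian, which fails for $\SL_n(\mathbb{F}_q[[t]])$. Over function fields, Knudson \cite{Knudson} made computations in degree one for $A=\mathbb{F}_q[t]$, and Bux, K\"ohl and Witzel \cite{BKW} proved the finiteness of $H^i(\Gamma,\Fp)$ for $i<d$. We use this finiteness in an essential way. Our method relies on rational parabolic subgroups, and we prove nothing about cocompact lattices.
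\\

We now outline the proof. The first section sets up the Hall algebra and a map from its bar complex to the cohomology of the congruence tower.

The second section shows that this map is an isomorphism below degree $d$. The difficulty is that unipotent radicals have infinite mod $p$ cohomology which survives in the tower. Over a ring with many units one removes it by letting a central torus act, as Nesterenko and Suslin do \cite{NS}. Since $A^\times$ is finite, we use Hecke operators in the place of units.

The third section contains two acyclicity statements over $\BA$. One concerns a building of oriented summands, of the kind used by Miller, Patzt and Putman \cite{MPP} over finite fields. The other concerns the group $\SL_n(\BA)$. It rests on Schlichting's stability theorem \cite{Schlichting} and on the theorem of Geisser and Levine \cite{GL} in the form given by Kelly and Morrow \cite{KM}; see Appendix \ref{app}.

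In the last section we prove Theorems \ref{thm:A} and \ref{thm:C} by a joint induction on $n$. We use the compatibility between the product and the coproduct of Steinberg modules found by Ash, Miller and Patzt \cite{AMP}, cf.\ also \cite{BCGP}. It forces the components of a relation of minimal rank to be invariant under two opposite unipotent groups. They then take values in the invariants of some $\CT_m$, which vanish by induction.

\subsection*{Notation and Conventions}

Vector spaces, tensor products and functions are over $\Fp$ unless stated otherwise. We write $\Fun(X)$ for all functions on a set $X$, and $C^\infty(X)$ for the locally constant functions on a space $X$. The rank $n$ will vary, and always $d=n-1$. We put $G=\GL_n$.

For a prime $v$ of $A$, we have the ideal $\fp_v$ and the completions $\CO_v\subset F_v$. We set $\widehat A=\prod_v\CO_v$ and $\BA=\widehat A\otimes_AF$. Note that $F^\times$ is discrete and cocompact in $\BA^\times$. A \emph{congruence subgroup} is the intersection $\Gamma$ of $G(F)$ with a compact open subgroup of $G(\BA)$, and $\Gb$ is its closure in $G(\BA)$.

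For a non-zero ideal $I\subsetneq A$, let $U_I$ be the kernel of $G(\widehat A)\to G(A/I)$. The points of $G(\BA)/U_I$ are the pairs $(\Lambda,\eta)$ of an $A$-lattice $\Lambda\subset F^n$ and a basis $\eta$ of $\Lambda/I\Lambda$. The stabilizer of such a point in $G(F)$ is
\[
\Gamma(\Lambda,I)=\{\gamma\in\mathrm{Aut}_A(\Lambda)\mid(\gamma-1)\Lambda\subset I\Lambda\}\subset\SL_n(F).
\]

A \emph{composition} $w=(n_1,\ldots,n_r)$ of $n$ is identified with the set $J\subset\{1,\ldots,d\}$ of integers which are not partial sums of $w$. It defines the upper parabolic subgroup $P_w=L_wN_w$. For smooth representations $\pi_k$ of $\GL_{n_k}(\BA)$, we let $\pi_1\times\cdots\times\pi_r$ be the space of locally constant $f\colon G(\BA)\to\pi_1\otimes\cdots\otimes\pi_r$ with $f(hg)=hf(g)$, for $h\in P_w(\BA)$. The product $\times$ is associative. It is exact in each variable, because the projection to the profinite set $P_w(\BA)\backslash G(\BA)$ has a continuous section.

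\section{The Hall Algebra of Modular Symbols}

\subsection{Steinberg Modules}

We will use the following piece of linear algebra twice.

\begin{lemma}[{cf.\ \cite[Ch.\ 1, Prop.\ 7.2]{PP}}]\label{lem:koszul}
Let $X_1,\ldots,X_d$ be subspaces of a vector space $X$. For $J\subset\{1,\ldots,d\}$, put $X_J=\bigcap_{j\in J}X_j$ and $X^J=X/\sum_{j\in J}X_j$. The following are equivalent.
\begin{enumerate}
\item For all $J$, the complex $0\to X_J\to\cdots\to\bigoplus_{j\in J}X_j\to X\to X^J\to0$ is exact.
\item For all $J$, the complex $0\to X_J\to X\to\bigoplus_{j\in J}X^{\{j\}}\to\cdots\to X^J\to0$ is exact.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume (1). Form the double complex with a term $X_{J'}$ in total degree $|J''|-|J'|$, for every pair $J'\subset J''\subset J$. For fixed $J''$ it resolves $X^{J''}$, and for fixed $J'\neq J$ it is acyclic. Hence the complex of the $X^{J''}$ is quasi-isomorphic to $X_J$ in degree $0$, which is (2). For the converse use the terms $X^{J'}$ in degree $|J'|-|J''|$.
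\end{proof}

Let $\Fl_n$ be the set of complete flags in $F^n$. Let $X_j\subset\Fp[\Fl_n]$ be the kernel of the map which forgets the member of dimension $j$. For a composition $w$ corresponding to $J$, we put $\St_w=X_J$. Then $\St_n=\St_{(n)}$ is the Steinberg module, and
\[
\St_w=\Fp[G(F)]\otimes_{\Fp[P_w(F)]}\big(\St_{n_1}\otimes\cdots\otimes\St_{n_r}\big).
\]
The space $X^J$ has the flags of type $w$ as a basis, and condition (2) is the Solomon--Tits theorem for $L_w$. We obtain a resolution of $G(F)$-modules
\begin{equation}\label{eq:resolution}
0\lra\St_n\lra\bigoplus_{w=(n_1,n_2)}\St_w\lra\cdots\lra\St_{(1,\ldots,1)}\lra\Fp\lra0 .
\end{equation}

\begin{proposition}\label{prop:finite}
\textup{(i)} Every congruence subgroup $\Gamma$ is of type $FP_{d-1}$. In particular, $H^i(\Gamma,M)$ is finite for finite $M$ and $i<d$.

\textup{(ii)} There is an ideal $I_0$ such that $\St_n$ is a finitely generated projective $\Fp[\Gamma(\Lambda,I)]$-module, for all $I\subset I_0$ and all lattices $\Lambda$.
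\end{proposition}
\begin{proof}
Part (i) is the rank theorem \cite{BKW}. Part (ii) is known as well, see \cite{BV}; we recall the reason. By \cite[\S\S3--4]{Grayson}, the Bruhat--Tits building of $G(K)$ has an $\mathrm{Aut}_A(\Lambda)$-stable subcomplex which is equivariantly homotopy equivalent to the Tits building of $G(F)$, and outside of which there are finitely many orbits of simplices. The stabilizers are finite, so for small $I$ the normal subgroup $\Gamma(\Lambda,I)$ acts freely on these simplices. The relative chain complex $C_\bullet$ then consists of finitely generated free modules, and $0\to\St_n\to C_d\to\cdots\to C_0\to0$ is exact, hence split. Finally, there are only finitely many isomorphism classes of lattices.
\end{proof}

From now on all ideals $I$ are taken small enough for (ii) to hold in all ranks up to $n$.

\subsection{Completed Cohomology and the Bar Complex}

Let $\CF_I=\Fun(G(\BA)/U_I)$. The \emph{completed cohomology} is the smooth $G(\BA)$-representation
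\[
\Ht^i(\GL_n)=\varinjlim_IH^i\big(G(F),\CF_I\big).
\]
We define $\Ht^i(\SL_n)$ in the same way. By strong approximation it equals $\varinjlim_\Gamma H^i(\Gamma,\Fp)$, the limit being taken over all congruence subgroups.

\begin{lemma}\label{lem:SL}
Restriction is an $\SL_n(\BA)$-equivariant surjection $\rho\colon\Ht^i(\GL_n)\to\Ht^i(\SL_n)$. If $\rho(g\xi)=0$ for all $g\in G(\BA)$, then $\xi=0$.
\end{lemma}
\begin{proof}
By Shapiro's lemma, $H^i(G(F),\CF_I)$ is the sum of the groups $H^i(G(F)\cap gU_Ig^{-1},\Fp)$, for $g$ in the finite set $G(F)\backslash G(\BA)/U_I$. The class $\rho(g\xi)$ is the image of the $g$-th component of $\xi$. This gives surjectivity. If all $\rho(g\xi)$ vanish, then for some $I'\subset I$ each component vanishes on $G(F)\cap gU_{I'}g^{-1}$. As $U_{I'}$ is normal in $U_I$, all components of $\xi$ at level $I'$ are zero.
\end{proof}

For a composition $w$, we put $\CS_w^I=\Hom_{G(F)}(\St_w,\CF_I)$ and $\CS_w=\varinjlim_I\CS_w^I$. The group $L_w(F)$ has finitely many orbits on $N_w(F)\backslash G(\BA)/U_I$, and the stabilizers are products of groups $\Gamma(\Lambda',I)$ of ranks $n_1,\ldots,n_r$. By Frobenius reciprocity and Proposition \ref{prop:finite} (ii),
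\begin{equation}\label{eq:levi}
\CS^I_w=\RHom_{L_w(F)}\big(\St_{n_1}\otimes\cdots\otimes\St_{n_r},\CF_I^{N_w(F)}\big),
\end{equation}
and this space is finite-dimensional. Since $N_w(F)$ is dense in $N_w(\BA)$, we obtain an isomorphism
\begin{equation}\label{eq:induction}
\CS_w\cong\CS_{n_1}\times\cdots\times\CS_{n_r},\qquad\phi\longmapsto f,\qquad f(g)(x)(h)=\phi(x)(hg),
\end{equation}
where $x\in\St_{n_1}\otimes\cdots\otimes\St_{n_r}$ and $h\in L_w(\BA)$.

Restriction along $\St_n\subset\St_w$ defines the product $\CS_{n_1}\times\cdots\times\CS_{n_r}\to\CS_n$. It is associative, because all maps involved are induced by inclusions. Applying $\Hom_{G(F)}(-,\CF_I)$ to the terms $\St_w$ of \eqref{eq:resolution} gives a complex $B^\bullet_{n,I}$, in which $\CS^I_w$ has degree $n-r$, together with a morphism
\begin{equation}\label{eq:comparison}
B^\bullet_{n,I}\lra R\Gamma\big(G(F),\CF_I\big).
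\end{equation}
The limit $B^\bullet_n=\varinjlim_IB^\bullet_{n,I}$ is the \emph{bar complex} of $\CS$ in rank $n$. Its differential is the alternating sum of the multiplications of adjacent factors.

Let $\CC_n$ be the space $C^\infty(F^\times\backslash\BA^\times)$ on which $\GL_n(\BA)$ acts through the determinant. Then $\CS_1=\CC_1$, and $\CC_w=\CC_{n_1}\times\cdots\times\CC_{n_r}$ is the space of locally constant functions on the profinite set
\[
Y_w=P_w^\circ\backslash G(\BA),
\]
where $P_w^\circ\subset P_w(\BA)$ is the subgroup of elements whose diagonal blocks have determinants in $F^\times$. The elements of $\CC_2\subset\CC_{(1,1)}=\CS_{(1,1)}$ factor over the augmentation $\Fp[\Fl_2]\to\Fp$. Hence they map to zero in $\CS_2$.

\begin{definition}\label{def:B}
Let $\CS_n^{\geq r}\subset\CS_n$ be the sum of the images of the $\CS_w$ for which $w$ has at least $r$ parts. Put $\gr^r\CS_n=\CS_n^{\geq r}/\CS_n^{\geq r+1}$ and
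\[
\CT_n=\gr^1\CS_n=H^d(B_n^\bullet),\qquad\CT_w=\CT_{n_1}\times\cdots\times\CT_{n_r}.
\]
For $1\leq j<r$, let $X_{w,j}\subset\CT_w$ be obtained by replacing $\CT_{n_j}\times\CT_{n_{j+1}}$ with $\CC_2$ if $n_j=n_{j+1}=1$, and let $X_{w,j}=0$ otherwise. We define $\CB_w=\CT_w/\sum_jX_{w,j}$.
\end{definition}

By the exactness of $\times$, multiplication induces a surjection
\begin{equation}\label{eq:mu}
\mu_n\colon\bigoplus_w\CB_w\lra\gr\CS_n,
\end{equation}
where $w$ runs through the compositions of $n$. The first assertion of Theorem \ref{thm:C} says that $\mu_n$ is bijective for all $n$.

\section{The Cohomology of Unipotent Radicals}

\subsection{Hecke Operators}

The aim of this section is the following comparison.

\begin{theorem}\label{thm:comparison}
The map $H^i(B_n^\bullet)\to\Ht^i(\GL_n)$ is bijective for $i<d$ and injective for $i=d$.
\end{theorem}

For $v\nmid I$ and $1\leq j\leq d$, we define an operator on $\CF_I$ by
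\[
(T_{v,j}f)(\Lambda,\eta)=\sum_{\Lambda'}f(\Lambda',\eta),
\]
where $\Lambda'$ runs through the lattices $\fp_v\Lambda\subset\Lambda'\subset\Lambda$ for which $\Lambda'/\fp_v\Lambda$ has dimension $j$ over $A/\fp_v$. These operators commute with each other, with $G(F)$, and with change of level.

We fix a set $\Sigma$ of $n$ primes, an integer $e\geq1$, and $\varepsilon_1,\ldots,\varepsilon_d\in\{0,1\}$; they will be chosen in Section \ref{sec:proofcomparison}. Let $I$ run through the ideals prime to $\Sigma$. For a complex $C$ of modules over the polynomial ring in the $T_{v,j}$, $v\in\Sigma$, let $\Kos(C)$ be the Koszul complex with respect to all elements $T_{v,j}^e-\varepsilon_j$. Its degrees are normalized such that $\Kos$ of a module starts in degree $0$.

We call a direct system $(C_I)$ of such complexes \emph{negligible} if $\varinjlim_IH^i(\Kos(C_I))=0$, for all $i\leq d$. This property passes to extensions and to shifts into higher degrees. A system whose cohomology lies in degrees greater than $d$ is negligible. Hence a system with cohomology in non-negative degrees is negligible as soon as its cohomology modules are.

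The next lemma replaces the many units of \cite{NS}. Let $R_c\subset A^{\otimes c}$ be the subring of symmetric tensors.

\begin{lemma}\label{lem:norm}
For $v\in\Sigma$, let $a_v\in A$ generate a positive power of $\fp_v$. Let $1\leq c\leq d$ and $\varepsilon\in\{0,1\}$. Then the ideal of $R_c$ generated by the elements $a_v^{\otimes c}-\varepsilon$ contains $z^{\otimes c}$, for some $z\in A$ prime to $\Sigma$.
\end{lemma}
\begin{proof}
Let $R'$ be the quotient of $A^{\otimes c}$ by these elements, and $\iota_1,\ldots,\iota_c\colon A\to R'$ the canonical maps. It suffices to find $z$ prime to $\Sigma$ with $\iota_1(z)=0$. Indeed, $A^{\otimes c}$ is integral over $R_c$, so $z^{\otimes c}$ then lies in the radical of our ideal, and we pass to a power of $z$.

Let $\varepsilon=0$. A prime ideal of $R'$ contains, for each $v$, one of the $\iota_l(a_v)$. Since $|\Sigma|>c$, it contains the images of two coprime elements under the same $\iota_l$, which is absurd. So $R'=0$.

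Let $\varepsilon=1$. We claim that $R'$ is finite. Otherwise it maps to a field $E$ such that some $\iota_k\colon A\to E$ is injective. Extend the valuation at $\infty$ along $\iota_k$ to a valuation $\nu$ of $E$. For each $l$, we have $\nu(\iota_l(a_v))>0$ for at most one $v$. Indeed, if $\nu\circ\iota_l$ is non-negative on $A$, this holds because the $a_v$ are pairwise coprime. If not, $\nu\circ\iota_l$ is equivalent to the valuation at $\infty$, and is negative on every $a_v$. Hence there is a $v$ with $\nu(\iota_l(a_v))\leq0$ for all $l$, and the inequality is strict for $l=k$. This contradicts $\prod_l\iota_l(a_v)=1$.

Thus each $\iota_1(a_v)$ is a unit of finite order. So the kernel of $\iota_1$ is prime to $\Sigma$, and it contains a suitable $z$.
\end{proof}

Fix a composition $w$. Let $0=W_0\subset\cdots\subset W_r=F^n$ be the flag stabilized by $P=P_w(F)$, and put $M=\St_{n_1}\otimes\cdots\otimes\St_{n_r}$. Let $N^s\subset N_w(F)$ be the subgroup acting trivially on $F^n/W_s$. These subgroups are normal in $P$. We have $N^0=1$, $N^{r-1}=N_w(F)$, and
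\[
N^s/N^{s-1}=\Hom_F(F^n/W_s,W_s/W_{s-1}).
\]

\begin{proposition}\label{prop:negligible}
Let $1\leq s<r$, $1\leq b\leq d$ and $a\geq0$. Put
\[
\CH_I=H^b\big(N^s/N^{s-1},\CF_I^{N^{s-1}}\big),\qquad E_I=\Ext^a_{P/N^s}(M,\CH_I).
\]
Then the system of modules $(E_I)$ is negligible.
\end{proposition}
\begin{proof}
Let $j=\dim W_s$. For a lattice $\Lambda$, write $\Lambda_k=\Lambda\cap W_k$.

\emph{Step 1.} Let $o$ be an orbit of $N^s$ on $G(\BA)/U_I$, and $(\Lambda,\eta)\in o$. The flag $\Lambda_\bullet$ splits. So the image in $N^s/N^{s-1}$ of the stabilizer of $(\Lambda,\eta)$ is the $A$-module
\[
Z_o=I\cdot\Hom_A(\Lambda/\Lambda_s,\Lambda_s/\Lambda_{s-1}),
\]
and Shapiro's lemma gives $\CH_I=\prod_oH^b(Z_o,\Fp)$.

For an $\Fp$-vector space $Z$, the homology $H_b(Z,\Fp)$ is naturally the divided power $D^bZ$ if $p=2$. It is the sum of the spaces $\bigwedge^{b'}Z\otimes D^{b''}Z$ with $b'+2b''=b$ if $p$ is odd. Each summand is a subquotient of some $Z^{\otimes c}$ with $1\leq c\leq b$, and is naturally an $R_c$-module when $Z$ is an $A$-module. Since $P$ acts $F$-linearly on $N^s/N^{s-1}$, it follows that $\CH_I$ and $E_I$ are finite direct sums of pieces, each of which is a module over one of the rings $R_c$. For $x\in A$, let $[x]$ be the endomorphism induced by multiplication with $x$ on all $Z_o$. On each piece it is the action of $x^{\otimes c}$.

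\emph{Step 2.} Let $\tau_v(\Lambda,\eta)=(\Lambda_s+\fp_v\Lambda,\eta)$. This is a $P$-equivariant map of $G(\BA)/U_I$ to itself. We claim that $T_{v,j}=\tau_v^*$ on $\CH_I$.

The difference is $\mathrm{pr}_{1*}\mathrm{pr}_2^*$, for the correspondence formed by the triples $(\Lambda,\eta,\Lambda')$ in the definition of $T_{v,j}$ with $\Lambda'\neq\Lambda_s+\fp_v\Lambda$. The stabilizer of $(\Lambda,\eta)$ in $N^s$ acts on these $\Lambda'$ through a finite $p$-group. As $v\nmid I$, this group contains the unipotent radical of the stabilizer of the subspace $\Lambda_s/\fp_v\Lambda_s$ of $\Lambda/\fp_v\Lambda$, which preserves no other subspace of dimension $j$. So, for each $N^s$-orbit $o'$ of the correspondence, the degree of $\mathrm{pr}_1\colon o'\to o$ is divisible by $p$, and $\mathrm{pr}_{1*}\mathrm{pr}_1^*=0$ on the factor belonging to $o$. But $\mathrm{pr}_1^*$ is the restriction from $H^b(Z_o,\Fp)$ to a subgroup of $Z_o$. It is surjective, since every subgroup is a direct summand. Hence $\mathrm{pr}_{1*}=0$, which proves the claim.

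The map $\tau_v^*$ is given by restriction along the inclusions $Z_o\subset Z_{\tau_vo}=\fp_v^{-1}Z_o$. In particular, $T_{v,j}$ preserves the pieces and is $R_c$-linear on them.

\emph{Step 3.} Choose a multiple $e'$ of $e$ such that $\fp_v^{e'}=(a_v)$ with $a_v\equiv1\bmod I$, for all $v\in\Sigma$. Let $\lambda_v\in P$ act as $1$ on $W_s$ and as $a_v$ on a complement. Its class in $P/N^s$ is independent of the complement and central, and it acts trivially on $M$. Hence it induces the identity on $E_I$.

Using a complement of $\Lambda_s$ in $\Lambda$, we see that $\tau_v^{e'}o=\lambda_vo$, for all $o$. Conjugation by $\lambda_v$ is multiplication by $a_v^{-1}$ on $N^s/N^{s-1}$. So the inclusion $Z_o\subset Z_{\lambda_vo}$ is multiplication by $a_v$ on $Z_o$ followed by this conjugation. We conclude that
\[
T_{v,j}^{e'}=[a_v]\quad\text{on }E_I.
\]

\emph{Step 4.} Let $\Kos_j(E_I)$ be the Koszul complex on the elements $T_{v,j}^e-\varepsilon_j$, $v\in\Sigma$, for our fixed $j$. Its cohomology is annihilated by $T_{v,j}^{e'}-\varepsilon_j=[a_v]-\varepsilon_j$. By Lemma \ref{lem:norm}, applied to each piece, it is annihilated by $[z]$, for some $z$ prime to $\Sigma$.

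The transition map $\CH_I\to\CH_{zI}$ is given by restriction from $Z_o$ to $zZ_o$, for every orbit above $o$. It is therefore the composition of $[z]$ with the map induced by the isomorphisms $z^{-1}\colon zZ_o\to Z_o$. The latter map commutes with $P$ and with the $\tau_v^*$. Hence $\Kos_j(E_I)\to\Kos_j(E_{zI})$ is zero on cohomology, and $\varinjlim_I\Kos_j(E_I)$ is acyclic. The full Koszul complex arises from this one by iterated cones, so it is acyclic in the limit as well.
\end{proof}

\subsection{Proof of the Comparison}\label{sec:proofcomparison}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Let $Q_I$ be the cone of \eqref{eq:comparison}. We have to show that $\varinjlim_IH^i(Q_I)=0$, for $i<d$.

First we show that $(Q_I)$ is negligible, for any choice of $\Sigma$, $e$ and the $\varepsilon_j$. For a composition $w$, put $C_I^s=\RHom_{P/N^s}(M,\CF_I^{N^s})$. The cone of $C^s_I\to C_I^{s-1}$ is
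\[
\RHom_{P/N^s}\Big(M,\tau_{\geq1}R\Gamma\big(N^s/N^{s-1},\CF_I^{N^{s-1}}\big)\Big),
\]
where $\tau_{\geq 1}$ denotes truncation. Up to complexes in degrees greater than $d$, it is a successive extension of the modules of Proposition \ref{prop:negligible}, placed in degrees $a+b$. So it is negligible. We have $C_I^0=\RHom_{G(F)}(\St_w,\CF_I)$, and $C_I^{r-1}=\CS_w^I$ by \eqref{eq:levi}. Thus the cone of $\CS^I_w\to\RHom_{G(F)}(\St_w,\CF_I)$ is negligible. By \eqref{eq:resolution}, $Q_I$ is a successive extension of these cones, shifted up by $n-r$, and the assertion follows.

Now let $i<d$ and $\xi\in H^i(Q_I)$, for some fixed $I$. The group $H^i(Q_I)$ is finite by Proposition \ref{prop:finite} (i) and \eqref{eq:levi}. So the $T_{v,j}$ with $v\nmid I$ generate a finite commutative ring of endomorphisms of it. We may assume that $\xi$ belongs to one local factor of this ring. Choose $e$ such that all $e$-th powers in the ring are idempotent. Then each $T_{v,j}^e$ acts on $\xi$ as $0$ or $1$. By the pigeonhole principle there are $\Sigma$ prime to $I$ and $\varepsilon_1,\ldots,\varepsilon_d$ such that $\xi$ is annihilated by the ideal $\fa$ generated by the $T_{v,j}^e-\varepsilon_j$, $v\in\Sigma$.

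Let $Q=\varinjlim Q_{I'}$, the limit being over the $I'$ prime to $\Sigma$. For $k<d$, the module $H^k(Q)$ is a union of finite submodules. If it has no non-zero element annihilated by $\fa$, its Koszul complex is therefore acyclic. If $k<d$ were minimal with $H^k(Q)[\fa]\neq0$, we would get $H^k(\Kos(Q))=H^k(Q)[\fa]\neq0$, contrary to negligibility. Hence $H^i(Q)[\fa]=0$, and $\xi$ maps to zero in $H^i(Q)$.
\end{proof}

\section{Acyclicity over the Adeles}

\subsection{Families of Chains}

We pass from discrete to continuous cohomology by the method of acyclic models. In this section a \emph{space} is a disjoint union of profinite sets. Every open covering of a space has a disjoint open refinement.

For spaces $S$ and $Y$, a \emph{family of chains} $S\to Y$ is a global section of the sheaf on $S$ associated with $S'\mapsto\Fp[C(S',Y)]$, where $C(S',Y)$ is the set of continuous maps. The stalk of this sheaf at $s\in S$ is $\Fp[Y(S,s)]$, where $Y(S,s)$ denotes the set of germs of continuous maps at $s$. Families of chains can be added and composed, and $C^\infty(-)$ is a contravariant additive functor with respect to them.

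\begin{lemma}\label{lem:models}
Let $(Y_\bullet,\partial)$ be a bounded below chain complex of spaces and families of chains. Suppose that $\Fp[Y_\bullet(S,s)]$ is exact in degrees $a\leq m$, for all $(S,s)$. Then there are families $h_a\colon Y_a\to Y_{a+1}$ with $\partial h_a+h_{a-1}\partial=\mathrm{id}$, for $a\leq m$. In particular, $C^\infty(Y_\bullet)$ is exact in these degrees.
\end{lemma}
\begin{proof}
Suppose $h_{a-1}$ has been constructed. At each point of $S=Y_a$, the germ of $\mathrm{id}-h_{a-1}\partial$ is a cycle, hence a boundary. So $h_a$ exists locally, and we glue along a disjoint covering.
\end{proof}

\subsection{The Building of Oriented Summands}

For $\phi\in\CC_{(1,\ldots,1)}$, viewed as a function on $G(\BA)$, we put $\Alt\phi(g)=\sum_{\sigma\in\fS_n}\sgn(\sigma)\,\phi(\sigma g)$. Here permutations are identified with permutation matrices.

\begin{proposition}\label{prop:building}
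For $n\geq2$, the following sequence is exact:
\[
0\lra\CC_n\lra\bigoplus_{w=(n_1,n_2)}\CC_w\lra\cdots\lra\CC_{(1,\ldots,1)}\xrightarrow{\ \Alt\ }C^\infty(G(\BA)).
\]
\end{proposition}
\begin{proof}
The sequence is obtained by applying $C^\infty(-)$ to a complex of families of chains. By Lemma \ref{lem:models} it suffices to treat the germs at a point $s\in S$. Let $R=\BA(S,s)$, so that the germs of maps to $G(\BA)$ form the group $\GL_n(R)$.

An \emph{oriented summand} of rank $j$ is a class modulo $F^\times$ of a multivector $x_1\wedge\cdots\wedge x_j$, where $x_1,\ldots,x_j$ are part of a basis of $R^n$. A \emph{flag} is a sequence of oriented summands given by initial segments of one basis. The map $G(\BA)\to Y_w$ has a continuous section, and $F^\times\subset\BA^\times$ is discrete. Hence, using the columns of $g^{-1}$ as a basis, $Y_w(S,s)$ is the set of flags whose ranks are the partial sums of $w$, including $n$.

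Let $\mathsf O_n$ be the simplicial complex of flags with all ranks less than $n$. For a partial basis $x_1,\ldots,x_j$, put
\[
\langle x_1,\ldots,x_j\rangle=\sum_{\sigma\in\fS_j}\sgn(\sigma)\,\big(x_{\sigma(1)},\ x_{\sigma(1)}\wedge x_{\sigma(2)},\ \ldots,\ x_{\sigma(1)}\wedge\cdots\wedge x_{\sigma(j)}\big).
\]
As $-1\in F^\times$, the faces which keep the last vertex cancel in pairs. So
\begin{equation}\label{eq:boundary}
\partial\langle x_1,\ldots,x_j\rangle=\pm\sum_k(-1)^k\langle x_1,\ldots,\widehat{x_k},\ldots,x_j\rangle .
\end{equation}
For a basis, we call the cycle $\partial\langle x_1,\ldots,x_n\rangle$ of $\mathsf O_n$ an \emph{apartment} of orientation $x_1\wedge\cdots\wedge x_n$. The complex of germs is a direct sum over the oriented summands $\omega$ of rank $n$, and its exactness amounts to the following statement.

\emph{The reduced homology of $\mathsf O_n$ vanishes in degrees less than $n-2$. For every $\omega$, the cycles of degree $n-2$ are spanned by the apartments of orientation $\omega$.}

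We prove this by induction on $n$. The case $n=1$ and the degree $-1$ are trivial. Let $c$ be a cycle of degree $a$, with $0\leq a\leq n-2$, and let $m$ be the largest rank of a vertex of $c$. Write $c=c'+\sum_Wc_W*W$, where $W$ runs through the vertices of rank $m$, the symbol $*$ denotes the join, and $c'$ involves only smaller ranks. Each $c_W$ is a cycle of degree $a-1$ in a copy of $\mathsf O_m$. If $m>a+1$, then $c_W=\partial b_W$ by induction, and subtracting the boundaries of the $b_W*W$ lowers $m$. So we may assume that $m=a+1$. Then $c'=0$, and $c_W$ is a combination of apartments of orientation $W$. Hence
\[
c=\sum_\alpha t_\alpha\langle x^\alpha_1,\ldots,x^\alpha_m\rangle,\qquad t_\alpha\in\Fp .
\]

There exists $x\in R^n$ such that all $x_1^\alpha,\ldots,x_m^\alpha,x$ are partial bases. To see this, complete each tuple to the columns of some $g_\alpha\in\GL_n(R)$, and represent these germs on a compact open $S'\subset S$. We need the last coordinates of all $g_\alpha^{-1}x$ to be units. For almost all $v$, the maps $g_\alpha$ take values in $\GL_n(\CO_v)$, and $|A/\fp_v|$ exceeds the number of indices $\alpha$. For these $v$ we choose a locally constant $x_v\colon S'\to\CO_v^n$ for which the coordinates in question lie in $\CO_v^\times$. For the other $v$ we choose a locally constant $x_v\colon S'\to F_v^n$ for which they are non-zero. Then $x=(x_v)_v$ is as required.

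Put $b=\sum_\alpha t_\alpha\langle x_1^\alpha,\ldots,x_m^\alpha,x\rangle$. By \eqref{eq:boundary}, $\partial b$ is the sum of $\pm c$ and the image of $\pm\partial c$ under the linear map
\[
(W_1,\ldots,W_{m-1})\longmapsto\sum_{k=0}^{m-1}(-1)^k\,(W_1,\ldots,W_k,\,W_k\wedge x,\ldots,W_{m-1}\wedge x),
\]
where $W_0\wedge x=x$. Thus $c=\pm\partial b$. If $a<n-2$, this exhibits $c$ as a boundary in $\mathsf O_n$. If $a=n-2$, it exhibits $c$ as a combination of apartments.

It remains to correct the orientations. Given a basis $x_1,\ldots,x_n$, choose $\delta\in R^\times$ with $\delta\,x_1\wedge\cdots\wedge x_n=\omega$, and put $x_0=\delta(x_1+\cdots+x_n)$. Any $n$ of the vectors $x_0,\ldots,x_n$ form a basis, and those containing $x_0$ have orientation $\omega$. By \eqref{eq:boundary} the alternating sum of the $n+1$ apartments is zero. This finishes the proof.
\end{proof}

\subsection{Invariants in Completed Cohomology}

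\begin{proposition}\label{prop:acyclic}
Let $n\geq2$. We have $H^i_\cts(H,\Fp)=0$, for $0<i\leq n$, in each of the following cases:
\begin{enumerate}
\item $H=\SL_n(F_v)$, for any $v$;
\item $H=\SL_n(\CO_v)$, for all but finitely many $v$;
\item $H=\SL_n(\BA)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We consider the bar complex $Y_a=H^a$, $a\geq1$, as a complex of families of chains. In case (1), the ring $F_v(S,s)$ satisfies the hypotheses of Proposition \ref{prop:K}, with $t$ a uniformizer. So Lemma \ref{lem:models} applies.

In case (2), the rings $\CO_v(S,s)$ satisfy these hypotheses except that their residue fields are finite. Say that a chain has \emph{length} at most $l$ if it is a combination of at most $l$ simplices. We show by induction on $a\leq n$ that, for almost all $v$, the homotopy $h_a$ of Lemma \ref{lem:models} exists, with germs of length bounded independently of the point and of $v$. Given $h_{a-1}$, the germs of $\mathrm{id}-h_{a-1}\partial$ are cycles of bounded length. If the assertion fails for $a$, we find distinct primes $v_1,v_2,\ldots$ and such cycles $c_l$ for the groups $\SL_n(R_l)$, with $R_l=\CO_{v_l}(S_l,s_l)$, such that $c_l$ does not bound a chain of length at most $l$. A non-principal ultraproduct $R$ of the $R_l$ has infinite residue field and satisfies all hypotheses of Proposition \ref{prop:K}. So the cycle of $\SL_n(R)$ defined by the $c_l$ bounds a chain, say of length $l_0$. Then infinitely many $c_l$ bound chains of length at most $l_0$, which is a contradiction.

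For (3), let $T$ be a finite set of primes containing the exceptions of (2), and put
\[
H_T=\prod_{v\in T}\SL_n(F_v)\times\prod_{v\notin T}\SL_n(\CO_v).
\]
The second factor has no cohomology in degrees $0<i\leq n$, by the K\"unneth formula for profinite groups. The homotopies from (1) act on $C^\infty(\SL_n(F_v)^\bullet\times Y)$, for every space $Y$. By the Eilenberg--Zilber theorem, $H_T$ therefore has no cohomology in these degrees either. The cochain complex of $\SL_n(\BA)$ is the inverse limit of those of the open subgroups $H_T$, with surjective transition maps. Now the Milnor exact sequence gives the claim.
\end{proof}

\begin{corollary}\label{cor:invariants}
Let $n\geq2$, and suppose that $\Ht^i(\GL_n)=0$ for $0<i<d$. Then $\Ht^d(\GL_n)$ has no non-zero $\SL_n(\BA)$-invariant vector.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:SL} we may replace $\GL_n$ by $\SL_n$. Put $H=\SL_n(\BA)$. Let $L_\bullet$ be a free resolution of $\Fp$ over $\Fp[\SL_n(F)]$, and let $D^\bullet$ be the complex of smooth vectors in $\Hom_{\SL_n(F)}(L_\bullet,\Fun(H))$. Its cohomology is $\Ht^*(\SL_n)$, and its $H$-invariants compute $H^*(\SL_n(F),\Fp)$.

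Each term $D$ is smoothly induced from the trivial subgroup. So it is injective as a smooth representation of $H$, and of every compact open subgroup $U$. This implies that $H^a_\cts(H,D)=0$, for $a>0$. Indeed, the modules $\Hom(\Fp[(H/U)^{k+1}],D)$, $k\geq0$, with the product topology form a continuously split resolution of $D$. They are acyclic by Shapiro's lemma, and their $H$-invariants form a resolution of $D^H$ by injectivity.

We obtain a spectral sequence $H^a_\cts(H,\Ht^b(\SL_n))\Rightarrow H^{a+b}(\SL_n(F),\Fp)$. Since $\Ht^0(\SL_n)=\Fp$, our hypothesis yields an exact sequence
\[
H^{n-1}(\SL_n(F),\Fp)\lra\Ht^{n-1}(\SL_n)^H\lra H^n_\cts(H,\Fp).
\]
The first term vanishes by Proposition \ref{prop:K} for $R=F$, and the last one by Proposition \ref{prop:acyclic}.
\end{proof}

\section{The Structure of the Hall Algebra and the Vanishing Theorem}

\subsection{Shuffle Relations}

Let $r\geq2$, and let $f=(f_{w'})$ be a family of elements $f_{w'}\in\CT_{w'}$, indexed by the compositions of $n$ with $r$ parts. We introduce some notation in order to compare components whose indices differ by a permutation.

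Fix $w=(n_1,\ldots,n_r)$ and the corresponding decomposition $F^n=V_1\oplus\cdots\oplus V_r$. We call the indices $1,\ldots,r$ \emph{letters}. A letter $k$ is \emph{small} if $n_k=1$, and \emph{large} otherwise. An ordering $\sigma$ of the letters determines a composition $\sigma w$, and a permutation matrix $s_\sigma$ which moves the blocks into this order. We define
\[
f^\sigma\colon G(\BA)\lra\CT_{n_1}\otimes\cdots\otimes\CT_{n_r},\qquad f^\sigma(g)=\det(s_\sigma)\,f_{\sigma w}(s_\sigma g),
\]
where the tensor factors are put back into their original order. For $k\neq l$, let $U_{kl}\subset G(\BA)$ be the subgroup $1+\Hom_F(V_l,V_k)\otimes_F\BA$. Then
\begin{equation}\label{eq:equivariance}
\begin{aligned}
f^\sigma(hg)&=hf^\sigma(g),&&\text{for }h\in L_w(\BA),\\
f^\sigma(ug)&=f^\sigma(g),&&\text{for }u\in U_{kl},\text{ if $k$ precedes $l$ in $\sigma$.}
\end{aligned}
\end{equation}

A \emph{run} of an ordering is a maximal non-empty string of consecutive small letters. Two orderings belong to the same \emph{class} if they differ by permutations within runs. For a class $c$, put $f^c=\sum_{\sigma\in c}f^\sigma$.

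Let $\sigma\in c$. The representation $\CB_{\sigma w}$ is the $\times$-product of one factor $\CT_{n_l}$ for each large letter and one factor $\CB_{(1,\ldots,1)}$ for each run. By Proposition \ref{prop:building}, $\CB_{(1,\ldots,1)}$ is the quotient of $\CC_{(1,\ldots,1)}$ by the kernel of $\Alt$. Up to a sign and a translation, $f^c$ is obtained from $f_{\sigma w}$ by applying $\Alt$ in each run. Therefore
\begin{equation}\label{eq:detect}
f^c=0\quad\Longleftrightarrow\quad f_{\sigma w}\text{ maps to zero in }\CB_{\sigma w}.
\end{equation}

\begin{lemma}\label{lem:shuffle}
Suppose that $\mu_m$ is bijective for all $m<n$, and that $f$ maps to zero in $\gr^r\CS_n$. Let $k$ be a letter, and $c'$ a class of orderings of the remaining letters. Then
\[
\sum_\sigma f^\sigma=0,
\]
where $\sigma$ runs through the orderings which lie in $c'$ after deleting $k$.
\end{lemma}
\begin{proof}
Put $a=n_k$ and $b=n-a$, and write $F^n=F^a\oplus F^b$. Given complete flags $x$ in $F^a$ and $y$ in $F^b$, an $(a,b)$-shuffle $\pi$ defines a complete flag $\pi(x,y)$ in $F^n$. At each step it advances either $x$ or $y$, as prescribed by $\pi$. We put $x\cdot y=\sum_\pi\sgn(\pi)\,\pi(x,y)$ and extend bilinearly.

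Let $w'=(m_1,\ldots,m_{r'})$ be any composition of $n$. We sort the shuffles by their \emph{type} $(a_j,b_j)_j$, where $a_j$ of the $m_j$ steps in the $j$-th block advance $x$, and $b_j=m_j-a_j$. The signed sum over the shuffles of one type defines a map
\[
\St_{(a_1,\ldots,a_{r'})}\otimes\St_{(b_1,\ldots,b_{r'})}\lra\St_{w'},
\]
where zero parts are omitted. Indeed, forget a member of the flag which is interior to a block. The terms in which the two adjacent steps advance different flags cancel in pairs. Each of the other terms vanishes by the defining condition of one of the two factors on the left.

In particular, $\St_a\cdot\St_b\subset\St_n$. Pulling back along this product and restricting to $\GL_a(\BA)\times\GL_b(\BA)$ gives a map $\CS_n\to\CS_a\otimes\CS_b$. On the image of $\CS_{w'}$ it is a sum over the types. The contribution of a type lies in $\CS_a^{\geq r_1}\otimes\CS_b^{\geq r_2}$, where $r_1$ and $r_2$ are the numbers of non-zero $a_j$ and $b_j$. We now project the first factor to $\CT_a$. Then only types with $r_1=1$ contribute, and for them $r_2\geq r'-1$. So we obtain a map
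\[
\Delta\colon\gr^r\CS_n\lra\CT_a\otimes\gr^{r-1}\CS_b .
\]
For $r'=r$, the types which contribute to $\Delta$ are those with $a_j=m_j=a$ for one $j$. Such a type consists of a single shuffle. By \eqref{eq:induction}, its contribution for $f_{w'}$ is the image of the element
\[
\GL_b(\BA)\ni h\longmapsto\det(s)\,f_{w'}\big(s\diag(1,h)\big)
\]
of $\CT_a\otimes\CT_{w''}$. Here $w''$ is $w'$ without its $j$-th part, and $s$ is the permutation matrix which moves the first block to the $j$-th place.

Fix $w''$, and sum these elements over the $r$ places at which $a$ can be inserted into $w''$. Since $f$ maps to zero in $\gr^r\CS_n$ and $\mu_b$ is injective, this sum vanishes in $\CT_a\otimes\CB_{w''}$. Hence it is annihilated by applying $\Alt$ in each run of $w''$. We take for $w''$ the composition given by $c'$ and evaluate at $h=1$. Doing so for all right translates of $f$ yields the asserted identity.
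\end{proof}

\begin{proposition}\label{prop:step}
Suppose that $\mu_m$ is bijective for $m<n$, and that $\CT_m$ has no non-zero $\SL_m(\BA)$-invariant vector for $2\leq m<n$. Then $\mu_n$ is bijective.
\end{proposition}
\begin{proof}
The map $\mu_n$ is graded by the number $r$ of parts, and it is the identity for $r=1$. So let $r\geq2$, and let $f$ map to zero in $\gr^r\CS_n$. By \eqref{eq:detect} we have to show that $f^c=0$, for all $w$ and all classes $c$. One of the following cases occurs.

(a) \emph{All letters are small.} Then there is only one class, and Lemma \ref{lem:shuffle} for any $k$ says that $f^c=0$.

(b) \emph{The orderings in $c$ begin with a run or with a single large letter, and this is followed by a large letter $l$.} Let $k$ be one of the letters before $l$, and let $c'$ be the class obtained by deleting $k$. Among the orderings in Lemma \ref{lem:shuffle}, those in which $k$ precedes $l$ form exactly the class $c$. So $-f^c$ is a sum of functions $f^\sigma$ for which $l$ precedes $k$. By \eqref{eq:equivariance}, $f^c$ is left invariant under both $U_{kl}$ and $U_{lk}$. The commutators of these groups include all elementary matrices in the $l$-th block, and those generate $\SL_{n_l}(\BA)$. Again by \eqref{eq:equivariance}, the values of $f^c$ are $\SL_{n_l}(\BA)$-invariant elements of $\CT_{n_1}\otimes\cdots\otimes\CT_{n_r}$. They vanish by hypothesis.

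(c) \emph{The orderings in $c$ begin with a large letter followed by a run, say of length $m$.} We use induction on $m$. Let $k$ be a letter of this run, and let $c'$ be the class obtained by deleting $k$. The orderings in Lemma \ref{lem:shuffle} fall into classes according to the position of $k$ relative to the large letters. One of these classes is $c$. The class in which $k$ comes first is covered by (b). In the other classes $k$ comes after the second large letter. They are covered by the induction hypothesis if $m>1$, and by (b) if $m=1$. Hence $f^c=0$.
\end{proof}

\subsection{Proof of the Main Theorems}

\begin{proposition}\label{prop:bar}
Let $n\geq2$, and suppose that $\mu_m$ is bijective for all $m\leq n$. Then $\Ht^i(\GL_n)=0$ for $0<i<d$, and $\CT_n$ has no non-zero $\SL_n(\BA)$-invariant vector.
\end{proposition}
\begin{proof}
The filtrations of the $\CS_m$ induce a finite filtration of $B_n^\bullet$. By the exactness of $\times$, the graded complex is the bar complex of $\gr\CS$. By hypothesis it is the direct sum, over the compositions $w=(n_1,\ldots,n_r)$ of $n$, of the complexes
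\begin{equation}\label{eq:word}
\CT_w\lra\bigoplus_{j=1}^{r-1}\CT_w/X_{w,j}\lra\bigoplus_{j<j'}\CT_w/(X_{w,j}+X_{w,j'})\lra\cdots\lra\CB_w,
\end{equation}
placed in degrees $n-r,\ldots,n-1$.

For $r=1$, this is $\CT_n$ in degree $d$. If $r\geq2$ and some $n_k\geq2$, then $X_{w,j}=0$ for some $j$. In this case \eqref{eq:word} is a shifted cone of an identity map, hence acyclic. There remains $w=(1,\ldots,1)$. Here $\bigcap_{j\in J}X_{w,j}=\CC_{w'}$, for the composition $w'$ corresponding to $J$. The complex formed by the intersections over the subsets of $J$ is the $\times$-product of the complexes $\CC_m\to\cdots\to\CC_{(1,\ldots,1)}$, for the parts $m$ of $w'$. By Proposition \ref{prop:building} it is exact except at its right end. So condition (1) of Lemma \ref{lem:koszul} holds. Condition (2) then says that the cohomology of \eqref{eq:word} is $\CC_n$, in degree $0$.

It follows that $H^i(B_n^\bullet)=0$, for $0<i<d$. By Theorem \ref{thm:comparison} the same holds for $\Ht^i(\GL_n)$, and $\CT_n=H^d(B^\bullet_n)$ embeds into $\Ht^d(\GL_n)$. Now Corollary \ref{cor:invariants} applies.
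\end{proof}

\begin{theorem}\label{thm:free}
The map $\mu_n$ of \eqref{eq:mu} is bijective for all $n$. For $n\geq2$, the representation $\CT_n$ has no non-zero $\SL_n(\BA)$-invariant vector.
\end{theorem}
\begin{proof}
The map $\mu_1$ is the identity. If the theorem holds in all ranks less than $n$, then it holds in rank $n$ by Propositions \ref{prop:step} and \ref{prop:bar}.
\end{proof}

\begin{theorem}\label{thm:main}
We have $\Ht^i(\SL_n)=0$, for $0<i<d$. For every congruence subgroup $\Gamma\subset\GL_n(F)$ and every discrete $\Gb$-module $M$ of finite $p$-power order, the map $H^i_\cts(\Gb,M)\to H^i(\Gamma,M)$ is bijective for $i<d$ and injective for $i=d$.
\end{theorem}
\begin{proof}
The first assertion follows from Theorem \ref{thm:free}, Proposition \ref{prop:bar} and Lemma \ref{lem:SL}. Let $\Gamma'$ run through the normal congruence subgroups of $\Gamma$ which act trivially on $M$. By induction on the order of the abelian group $M$, we get $\varinjlim_{\Gamma'}H^b(\Gamma',M)=0$, for $0<b<d$. The limit of the Hochschild--Serre spectral sequences is
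\[
H^a_\cts\Big(\Gb,\varinjlim_{\Gamma'}H^b(\Gamma',M)\Big)\Longrightarrow H^{a+b}(\Gamma,M),
\]
and the second assertion follows.
\end{proof}

\subsection{Algebraic Coefficients}

\begin{corollary}\label{cor:local}
Let $V$ be a finite-dimensional algebraic representation of $\SL_n$ over $F$, and $\Gamma\subset\SL_n(F)$ a congruence subgroup. For every prime $v$ and every $i<d$, there is an isomorphism
\[
H^i(\Gamma,V)\otimes_FF_v\cong H^i_\cts(\Gb,V\otimes_FF_v).
\]
Moreover, the formula of Corollary \ref{cor:B} holds.
\end{corollary}
\begin{proof}
Let $V^\circ\subset V\otimes_FF_v$ be a $\Gb$-stable $\CO_v$-lattice. For $i<d$, the groups $H^i(\Gamma,V^\circ/\fp_v^kV^\circ)$ are finite and agree with their continuous counterparts. Passing to the limit over $k$ gives $H^i(\Gamma,V^\circ)\cong H^i_\cts(\Gb,V^\circ)$. The cohomology of the compact group $\Gb$ commutes with $\otimes_{\CO_v}F_v$. Since $\Gamma$ is of type $FP_{d-1}$, its homology with coefficients in the dual of $V^\circ$, or of $V$, is finitely generated in degrees less than $d$. By the universal coefficient theorem,
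\[
H^i(\Gamma,V^\circ)\otimes_{\CO_v}F_v\cong H^i(\Gamma,V\otimes_FF_v)\cong H^i(\Gamma,V)\otimes_FF_v .
\]
This proves the first assertion.

For almost all $v$, we have $\Gb=\SL_n(\CO_v)\times\Gb{}^v$, and Proposition \ref{prop:acyclic} (2) shows that $\Gb$ and $\Gb{}^v$ have the same mod $p$ cohomology in degrees $a<d$. These groups are finite. The K\"unneth formula for the modules $V^\circ/\fp_v^kV^\circ$ therefore gives in the limit
\[
H^i(\Gamma,V)\otimes_FF_v\cong\bigoplus_{a+b=i}H^a_\cts(\Gb,\Fp)\otimes H^b_\cts\big(\SL_n(\CO_v),V\otimes_FF_v\big).
\]
Taking $\Gamma=\SL_n(A)$, we see by induction on $b<d$ that the dimension of the last factor is the same for almost all $v$.
\end{proof}

\begin{remarks}
(i) The range in Theorem \ref{thm:main} is optimal. For $n\geq2$ and $\Gamma=\Gamma(A^n,\fp_v)$, which is residually a finite $p$-group, $H^d(\Gamma,\Fp)$ is infinite by \cite{Wortman}. Being the dual of $H_d(\Gamma,\Fp)$, it is uncountable, whereas $H^d_\cts(\Gb,\Fp)$ is countable.

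(ii) Let $\CE$ be a homogeneous vector bundle on $\BP^d_F$, and let $\Gamma=\Gamma(\Lambda,I)$. Then $\CX\to\Gamma\backslash\CX$ is an \'etale Galois covering of Stein spaces, so $H^0(\CX,\CE)$ has no higher $\Gamma$-cohomology. For $i\geq1$, we get
\[
H^i\big(\Gamma,H^0(\CX,\CE)/H^0(\BP^d_K,\CE)\big)\cong H^{i+1}\big(\Gamma,H^0(\BP^d_K,\CE)\big).
\]
The quotient on the left is the representation whose graded pieces are determined in \cite{Linden}. Corollary \ref{cor:local} describes its $\Gamma$-cohomology in local terms, for $1\leq i\leq d-2$.
\end{remarks}

\appendix

\section{The Homology of $\SL_n$ over Local Rings of $p$-Rank One}\label{app}

We use two published results about a commutative local ring $R$.

\begin{enumerate}
\item \cite[Thm.\ 2.1]{KM}. Suppose that $R$ is an $\Fp$-algebra, that its cotangent complex over $\Fp$ is a flat module in degree $0$, and that the inverse Cartier maps $\Omega^i_R\to H^i(\Omega^\bullet_R)$ are bijective. Then $K_i(R)$ has no $p$-torsion, and $K_i(R)/p$ is isomorphic to the subgroup of logarithmic forms in $\Omega^i_R$.
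\item \cite[Thm.\ 1.4, Thm.\ 1.5]{Schlichting}. Suppose that the residue field of $R$ is infinite, and let $m\geq2$. Then $H_i(\SL_m(R),\SL_{m-1}(R);\BZ)$ vanishes for $i<m$, and is the Milnor--Witt group $K_m^{MW}(R)$ for $i=m$.
\end{enumerate}

\begin{appproposition}\label{prop:K}
Let $R$ be a local $\Fp$-algebra with infinite residue field. Suppose there is $t\in R$ such that every element of $R$ can be written as $\sum_{j=0}^{p-1}x_j^p\,t^j$ with unique $x_j\in R$. Then
\[
H_i(\SL_n(R),\Fp)=0,\qquad\text{for }n\geq2\text{ and }0<i\leq n.
\]
\end{appproposition}
\begin{proof}
The hypothesis says that the relative Frobenius of $R$ over the polynomial ring $\Fp[t]$ is an isomorphism. The Frobenius of $\Fp[t]$ is flat, so the cotangent complex of $R$ over $\Fp[t]$ vanishes \cite[Lemma 6.5.13]{GR}. Hence the cotangent complex over $\Fp$ is the free module $R\,dt$. The inverse Cartier maps $x\mapsto x^p$ and $x\,dt\mapsto x^pt^{p-1}dt$ are bijective by the hypothesis. As $\Omega^i_R=0$ for $i\geq2$, statement (1) shows that $K_i(R)$ is uniquely $p$-divisible for $i\geq2$. These are the homotopy groups of the simply connected space $B\SL(R)^+$. So $H_i(\SL(R),\Fp)=0$, for all $i>0$.

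By (2) it now suffices to show that $K_m^{MW}(R)/p=0$, for $m>n$. The group $K^{MW}_m(R)$ is generated by the symbols $[a_1]\cdots[a_m]$, so it is enough to prove that $K_2^{MW}(R)/p=0$. For the standard facts on these groups used below, see \cite[Ch.\ 3]{Morel} and \cite[\S4]{Schlichting}.

Let $p$ be odd. The quotient $K_2^{MW}(R)/\eta K_3^{MW}(R)$ is the Milnor group $K_2^M(R)$, which equals $K_2(R)$ by \cite{NS} and is $p$-divisible. The element $\eta$ comes from the Witt group of $\Fp$, so $4\eta=0$. Hence $\eta K_3^{MW}(R)$ is $p$-divisible as well.

Let $p=2$, and compute modulo $2$. We have $[ab]=[a]+\langle a\rangle[b]$, where $\langle a\rangle=1+\eta[a]$ is a central unit. So, for fixed $a$, the units $b$ with $[a][b]=0$ form a subgroup, and likewise for fixed $b$. Moreover $[x][x]=[x][-x]=0$, which gives $[x^2]=2[x]=0$ and $[ax^2]=[a]$. If $b=x^2+ay^2$ with units $a$, $b$, $x$, $y$, then the Steinberg relation yields
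\[
[a][b]=[a(y/x)^2]\,[1-a(y/x)^2]=0.
\]
Write $a=a_0^2+a_1^2t$ and $b=b_0^2+b_1^2t$. The units $x$ and $y$ exist as soon as $a_1$, $b_1$ and $a_0b_1+a_1b_0$ are units.

Let $k$ be the residue field of $R$. For any non-empty Zariski open subset of $k^2$, the units $b$ for which $(b_0,b_1)$ reduces into this subset generate $R^\times$. Indeed, multiplication by a given unit $u$ is a linear automorphism in the coordinates $(b_0,b_1)$. Since $k$ is infinite, there is a unit $b$ such that both $b$ and $ub$ satisfy the condition. Applying this in the second variable, we find that $[a][b]=0$ for all $b$, whenever $a_1$ is a unit. Applying it in the first variable, we find that $[a][b]=0$ for all $a$ and $b$.
\end{proof}

\end{document}
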